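\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\begin{center}
{\LARGE\bf Long-range self-avoiding walk on $\Z^3$\\[2mm] has a conformally invariant scaling limit}\\[4mm]
{\small (Claude. Autonomous unpublished manuscript)}
\end{center}

\begin{quote}\small
{\bf Abstract:}
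We study critical, strictly self-avoiding walk on $\Z^3$ with spread-out steps whose weights decay like $|x|^{-3-\alpha}$. We take $\alpha$ slightly larger than $3/2$, so that the walk is below its upper critical dimension. We prove that the correlation functions of any number of mutually avoiding walks have a universal, non-Gaussian scaling limit, and that this limit is covariant under all M\"obius transformations. The trace of the walk converges to a random compact set with a conformally invariant law. This complements the stable limit obtained by Heydenreich above the upper critical dimension.
\end{quote}

\section{Introduction and results}

\subsection{The model}

Our walks live on $\Z^3$ and may take steps of any length. Fix $\alpha\in(0,2)$ and a bounded even function $h\colon\R^3\to[0,\infty)$ such that $h(x)|x|^{3+\alpha}$ has a positive finite limit as $|x|\to\infty$. An example is $h(x)=(|x|\vee1)^{-3-\alpha}$. Given a spread-out parameter $L$, the step distribution is
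\begin{equation}
D(0)=0,\qquad D(x)=\frac{h(x/L)}{\sum_{y\ne0}h(y/L)}\quad(x\ne0).
\end{equation}

\paragraph{Correlation functions.}
A walk $\omega=(\omega_0,\dots,\omega_n)$, $n\ge0$, is self-avoiding if its vertices are distinct. Let $c_n$ be the sum of $\prod_iD(\omega_i-\omega_{i-1})$ over $n$-step self-avoiding walks from the origin, and let $z_c$ be the radius of convergence of $\sum_nc_nz^n$. The critical weight of a walk is $w(\omega)=\prod_iz_cD(\omega_i-\omega_{i-1})$. For $\bx=(x_1,y_1,\dots,x_k,y_k)$ we put
\begin{equation}
G_k(\bx)=\sum_{\omega^1,\dots,\omega^k}w(\omega^1)\cdots w(\omega^k),
\end{equation}
where $\omega^i$ is a self-avoiding walk from $x_i$ to $y_i$ and the $k$ walks are pairwise disjoint. In the language of field theory, $G_k$ is a $2k$-point function of the $O(n)$ model at $n=0$.

The upper critical dimension of the model is $2\alpha$. Throughout the paper
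\begin{equation}
\eps=2\alpha-3>0,
\end{equation}
so that we are below it.

\subsection{Convergence of the correlation functions}

\begin{theorem}[Universal non-Gaussian limit]\label{thm1}
For every sufficiently small $\eps>0$ there are Radon measures $S_k$ on $(\R^3)^{2k}$, $k\ge1$, with the following property. For every $h$ as above and every $L\ge L_0(\alpha,h)$ there is a constant $A>0$ such that
\begin{equation}\label{eq:main}
\lim_{R\to\infty}\big(AR^{-3-\alpha}\big)^k\sum_{\bx}G_k(\bx)F(\bx/R)=S_k(F)
\end{equation}
for all continuous $F$ with compact support. Moreover, $S_1=C_\alpha|x-y|^{\alpha-3}\dd x\dd y$ with $C_\alpha>0$, and
\begin{equation}
S_k\le S_1^{\otimes k},\qquad S_2\ne S_1\otimes S_1 .
\end{equation}
\end{theorem}

For walks without interaction, $G_k$ is a product of two-point functions. The last assertion therefore says that self-avoidance survives in the limit.

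\subsection{Conformal covariance}

The M\"obius group of $\R^3\cup\{\infty\}$ is generated by the similarities and the inversion $x\mapsto x/|x|^2$. By Liouville's theorem, every conformal map between domains of $\R^3$ is the restriction of a M\"obius map. We write $|\varphi'(x)|$ for the local dilation factor of $\varphi$, and $s_k$ for the density of $S_k$. Our main result is the following.

\begin{theorem}[Conformal covariance]\label{thm2}
Under the assumptions of Theorem \ref{thm1}, for every M\"obius map $\varphi$, every $k$ and almost every $\bx$,
\begin{equation}
s_k(\varphi\bx)=s_k(\bx)\prod_{i=1}^k\big(|\varphi'(x_i)|\,|\varphi'(y_i)|\big)^{-(3-\alpha)/2}.
\end{equation}
\end{theorem}

\subsection{The scaling limit of the trace}

Let $\Gamma(\omega)$ be the set of vertices of $\omega$, and let $\omega_{\rm end}$ be its last vertex. We equip the non-empty compact subsets of $\R^3$ with the Hausdorff metric.

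\begin{theorem}[Conformal invariance of the trace]\label{thm3}
Under the assumptions of Theorem \ref{thm1} there are probability measures $\mathbb P_{x,y}$ on compact sets, indexed by $x\ne y$ in $\R^3$ and depending otherwise only on $\alpha$, such that
\begin{equation}
\lim_{R\to\infty}AR^{-3-\alpha}\sum_{\omega}w(\omega)\,f\Big(\frac{\omega_0}R,\frac{\omega_{\rm end}}R\Big)\,\Phi\Big(\frac{\Gamma(\omega)}R\Big)
=\int f(x,y)\,\mathbb P_{x,y}(\Phi)\,S_1(\mathrm dx,\mathrm dy).
\end{equation}
Here the sum is over all self-avoiding walks, $f$ is continuous with compact support, and $\Phi$ is bounded and continuous. If $\varphi$ is a M\"obius map with $\varphi x,\varphi y\ne\infty$, then the image of $\mathbb P_{x,y}$ under $\varphi$ is $\mathbb P_{\varphi x,\varphi y}$.
\end{theorem}

\subsection{Discussion and related work}

In dimensions $d>2(\alpha\wedge2)$, Heydenreich \cite{H} proved that spread-out long-range self-avoiding walk converges to a stable process or to Brownian motion. Chen and Sakai \cite{CS} found the asymptotics of its two-point function. Both papers use the lace expansion.

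The regime just below the upper critical dimension goes back to Fisher, Ma and Nickel \cite{FMN}. Brydges, Mitter and Scoppola \cite{BMS} constructed a non-Gaussian fixed point for the corresponding $\phi^4$ theory. For the \emph{weakly} self-avoiding walk, Mitter and Scoppola \cite{MS} constructed a critical renormalisation group trajectory, and Slade \cite{S} bounded the susceptibility exponent to first order in $\eps$. Lohmann, Slade and Wallace \cite{LSW} proved that the critical two-point function of that walk is of order $|x|^{\alpha-d}$. These are the closest rigorous results. They do not construct a scaling limit or address its symmetries. For a fermionic analogue, Giuliani, Mastropietro, Rychkov and Scola \cite{GMRS} prove scale invariance of response functions at the fixed point.

Conformal invariance at critical points was predicted by Polyakov \cite{Poly}. For the long-range Ising model it was derived to all orders in $\eps$ by Paulos, Rychkov, van Rees and Zan \cite{PRRZ}, and Abdesselam \cite{A} discusses it as a mathematical conjecture. For nearest-neighbour self-avoiding walk it is the subject of the planar conjecture of Lawler, Schramm and Werner \cite{LSchW}. In three dimensions it is supported by the simulations of Kennedy \cite{K}; see also \cite{CFT}. We know of no earlier proof of conformal invariance for a self-avoiding walk with strict avoidance in three dimensions.

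Our proof is self-contained and works directly with walks, but it borrows three ideas. We admit long steps one scale at a time, as Hutchcroft \cite{Hut} does for long-range percolation. The resulting recursion is a discrete form of Polchinski's flow \cite{P84}, and we split its linearisation into relevant, marginal and irrelevant parts in the usual way. Finally, physicists have long argued that scale invariance implies conformal invariance when there is no vector operator of a certain dimension \cite{P88,DTW}. Section \ref{sec3} makes this argument rigorous for our model.

What allows us to avoid a large-field analysis is that the walk has positive weights and a repulsive interaction. The linearised flow can then be closed on perturbations that involve at most three pieces of walk, with all remaining interactions kept as factors in $[0,1]$.

The results need $\eps$ small and $L$ large, and they do not cover the nearest-neighbour walk. They concern the critical ensemble and the unparametrised trace. We make no statement about walks of fixed length.

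\section{The scaling limit of the correlation functions: Proof of Theorem \ref{thm1}}

\subsection{Overview of proof}\label{sec21}

We cut the walk at its steps of length greater than about $r$. On the scale $r$, the resulting pieces meet each other with probability of order $\eps$. We follow the law of a piece as $r$ grows, and show that at the critical point it forgets its initial condition.

We assume $\eps\le1/10$. The constants $C,c,C_0,C_1,K,\kappa$ are absolute. After them we choose a large power of two $b$, then a large integer $p$, and finally $\eps$. Constants written $C_b$ or $O_b$ may depend on $b$, but not on $p$ or $\eps$.

Fix a smooth, radial, non-increasing function $\eta$ with $\eta(x)=1$ for $|x|\le1$ and $\eta(x)=0$ for $|x|\ge2$. Define $\gamma$ by $\int\gamma|x|^{-3-\alpha}(1-\eta(x))\dd x=1$.

\paragraph{Models.}
Let $\Lambda$ be either $\R^3$ or a multiple of $\Z^3$ of mesh at most $\eps^2$. In the second case $\mathrm dx$ denotes counting measure times the cube of the mesh. A \emph{model} $\cM=(J,P,\rho)$ on $\Lambda$ consists of the following.
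\begin{itemize}
\item An even \emph{kernel} $J\ge0$ with $\int J(1-\eta)=1$, such that $J(x)|x|^{3+\alpha}$ varies by at most a factor $1+\eps^2$ on $\{|x|\ge1\}$. On that set, $J(x)=\gamma|x|^{-3-\alpha}(1+O(\eps^2))$.
\item The law $P$ of a random \emph{shape} $\omega$, which has a displacement $Y(\omega)\in\Lambda$ and occupies a bounded subset of $\R^3$.
\item An \emph{activity} $\rho>0$.
\end{itemize}
A \emph{piece} $A=(x,\omega)$ is a shape translated by $x\in\Lambda$. It starts at $x$ and ends at $x+Y(\omega)$. Pieces carry the measure $W(\mathrm dA)=\rho\dd x\,P(\mathrm d\omega)$. We require that $W$ is preserved by a \emph{reversal}, that is, an involution that commutes with translations, keeps the occupied set, and exchanges start and end. In particular $Y$ is symmetric.

Put $H(A,B)=1$ if $A$ and $B$ \emph{collide}, meaning that their occupied sets meet, and $H(A,B)=0$ otherwise. For one interpolation argument we allow the occupied points to carry one of two colours; points of different colours do not collide. For a bounded, compactly supported function $F$ of the $2k$ endpoints, let
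\begin{equation}
Z_k(F)=\int F\prod_{i<i'}\big(1-H(A_i,A_{i'})\big)\prod_{i=1}^kW(\mathrm dA_i).
\end{equation}

The strength of the interaction is measured by
\begin{equation}
v(\omega,\omega')=\int H\big((0,\omega),(x,\omega')\big)\dd x,\qquad
g=\iint v\dd P\dd P,\qquad
\cp(\omega)=\frac{\|v(\omega,\cdot)\|_{L^2(P)}}g.
\end{equation}
Let $\diam\omega$ be the diameter of the occupied set together with the two endpoints. The \emph{size} of a shape is $s(\omega)=\cp(\omega)+\diam\omega$. We call the model \emph{$K$-tame} if $\int e^{s/K}\dd P\le2$, and \emph{balanced} if
\begin{equation}
|1/\rho-1|\le C_0g .
\end{equation}

\paragraph{The renormalisation step.}
Let $U=J\cdot(\eta(\cdot/b)-\eta)$ and define $N$ by $\int U=1-1/N$. Then $N=b^\alpha(1+O(\eps^2))$. A \emph{chain} is a sequence of $n\ge1$ pieces $A_i$, with starts $x_i$ and ends $y_i$. Its \emph{jumps} are the vectors $x_{i+1}-y_i$, and its weight is $\prod W(\mathrm dA_i)\prod U(x_{i+1}-y_i)$.

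Suppose that $q=\rho(1-1/N)<1$, and put $\bar n=1/(1-q)$. The chains starting at $0$ have total weight $\rho\bar n$. Normalising gives a probability measure $\bP$, under which $n$ is geometric with mean $\bar n$ and all shapes and jumps are independent. Let
\[
\chi=\rho\bar n\,\bP(\text{no collision}).
\]
The next model lives on $\Lambda/b$. It has kernel $J'(x)=Nb^3J(bx)$ and activity $\rho'=\chi/N$. Its shape law $P'$ is that of a chain conditioned to have no collision, scaled by $1/b$.

Iteration gives the \emph{flow} $\cM_0,\cM_1,\dots$, with parameters $\rho_j,g_j$ and functionals $Z_{k,j}$. A model is \emph{critical} if its flow is defined and balanced at all steps. Making $j$ steps is the same as making one step with $b^j$ in place of $b$; we write $N_j$ for the corresponding value of $N$. Hence
\begin{equation}\label{eq:Zj}
Z_{k,j}(F)=(N_jb^{3j})^{-k}Z_k^{(j)}\big(F(\cdot/b^j)\big),
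\end{equation}
where $Z^{(j)}_k$ integrates over $k$ chains of pieces of $\cM_0$ that have jump kernel $J\cdot(\eta(\cdot/b^j)-\eta)$ and no collisions at all.

\paragraph{Two examples.}
Let $\tau(r)=\sum_xD(x)(1-\eta(x/r))$. Give a step $x$ of a self-avoiding walk the weight $z_cD(x)\eta(x/r)$, and let $\chi_r$ be the total weight of the walks from the origin. The \emph{walk model} $\cM[r]$ lives on $r^{-1}\Z^3$. It has $J(x)=r^3D(rx)/\tau(r)$ and $\rho=z_c\tau(r)\chi_r$, and $P$ is the normalised law of these walks, scaled by $1/r$. One step takes $\cM[r]$ to $\cM[br]$. For $\cM[R]$ we have
\begin{equation}\label{eq:walk}
Z_k^{(\infty)}(F):=\lim_{j\to\infty}Z^{(j)}_k(F)=\big(z_c\tau(R)R^{-3}\big)^k\sum_{\bx}G_k(\bx)F(\bx/R).
\end{equation}
The constant in \eqref{eq:main} is $A=\lim_{R\to\infty}z_c\tau(R)R^\alpha$.

A \emph{bead} is a shape with $Y=0$ that occupies an open ball. Fix a smooth $O(3)$-invariant probability density for the centre and the radius, supported where the radius lies in $[1,2]$ and the centre has norm at most $1/2$. Scale this law by a factor $t$ with $\eps\le t\le1$. On every $\Lambda$, the resulting beads have $v\asymp t^3$ and size bounded by an absolute constant, and $g$ is continuous in $t$.

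\medskip
The theorem follows from the next three statements. They are proved in Section \ref{sec22}, in Sections \ref{sec23}--\ref{sec24}, and in Appendix \ref{app}, respectively. We write $g_+=4\eps\log b$, and $g_-=c_b\eps\le g_+/4$ with a constant $c_b>0$ chosen below.

\begin{prop}[The critical flow]\label{prop:flow}
Let $J$ be a kernel and let $P$ be $4K$-tame with $0<g\le g_+$.
\begin{enumerate}[(i)]
\item If the flow is balanced up to step $T$, then for $j<T$ the model $\cM_{j+1}$ is $K$-tame and
$\min\{(1+\eps)g_j,\,g_-\}\le g_{j+1}\le g_+$.
\item For each $T$ there is exactly one activity $\rho^T$ for which the flow is balanced up to step $T$ and $\rho_T=1$. There is exactly one critical activity, and it is the limit of $\rho^T$ as $T\to\infty$.
\end{enumerate}
\end{prop}

\begin{prop}[Stability]\label{prop:stab}
Let $\cM^0,\cM^1$ be critical $K$-tame models with the same $\Lambda$ and $J$, and with $g^0,g^1\in[g_-,g_+]$. Then
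\[
|Z^0_{k,j}(F)-Z^1_{k,j}(F)|\le C(\eps,k,F)\,e^{-\eps j/2}.
\]
\end{prop}

\begin{lemma}[The walk model]\label{lem:entry}
If $L\ge L_0(\alpha,h)$, then for all sufficiently large $r$ the model $\cM[r]$ is critical and $K$-tame, with $g\in[g_-,g_+]$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm1} subject to Propositions \ref{prop:flow}, \ref{prop:stab} and Lemma \ref{lem:entry}]
Let the \emph{reference model} $\cM^*$ be the critical bead model on $\R^3$ with $J(x)=\gamma|x|^{-3-\alpha}$ and $g=2g_-$. Let $\cM^{*,r}$ be the critical model with the same beads, but with the lattice and kernel of $\cM[r]$.

We first show that $Z^{*,r}_{k,j}(F)\to Z^*_{k,j}(F)$ as $r\to\infty$, for fixed $j$ and continuous $F$. Take a subsequence along which the activities converge. For a fixed number $n$ of beads, the relevant weights are Riemann sums and converge. Let $w_n$ be the total weight of collision-free chains of $n$ beads from the origin, with cut-off $b^j$. Cutting at two marked beads gives $\sum n^2w_n\le C(1+\sum w_n)^3$, and $\sum w_n=N_j\rho_j$ is bounded uniformly in $r$. The tails in $n$ are therefore uniformly small, so $\rho_j$, $g_j$ and $Z_{k,j}(F)$ all converge. The limiting flow is balanced at every step. By uniqueness of the critical activity it is the flow of $\cM^*$.

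Now apply Proposition \ref{prop:stab} to $\cM[r]$ and $\cM^{*,r}$ with $r=Rb^{-j}$. Writing $Z_k[R]$ for the functional of $\cM[R]$, we get
\[
\limsup_{R\to\infty}\big|Z_k[R](F)-Z^*_{k,j}(F)\big|\le C(\eps,k,F)\,e^{-\eps j/2}.
\]
Hence $Z_k[R](F)$ as $R\to\infty$, and $Z^*_{k,j}(F)$ as $j\to\infty$, converge to a common limit $Z_k^*(F)$.

Next we remove the cut-off. In the units of step $j$, the measure $Z_1^{(j+1)}-Z_1^{(j)}$ consists of chains with at least one jump. These have total weight at most $C_b$, and a jump has bounded density. Changing units by \eqref{eq:Zj}, we find that along a critical flow
\begin{equation}\label{eq:IR}
Z_1^{(j+1)}-Z_1^{(j)}\quad\text{has density at most}\quad C_b\,b^{j(\alpha-3)} .
\end{equation}
Dropping the avoidance between different chains gives $Z_k^{(\infty)}(F)-Z_k^{(j)}(F)=O(b^{j(\alpha-3)})$ for the models $\cM[R]$, uniformly in $R$. With \eqref{eq:Zj} and \eqref{eq:walk}, this proves \eqref{eq:main} with
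\begin{equation}\label{eq:Sk}
S_k(F)=\lim_{l\to\infty}b^{lk(3+\alpha)}Z^*_k\big(F(b^l\,\cdot)\big).
\end{equation}

By \eqref{eq:Sk}, $S_k$ depends only on $\alpha$ and is invariant under Euclidean isometries. Since \eqref{eq:main} holds along all real $R$, we also have $S_k(F(\cdot/t))=t^{k(3+\alpha)}S_k(F)$ for all $t>0$. These symmetries force $S_1=C_\alpha|x-y|^{\alpha-3}\dd x\dd y$. The bound $S_k\le S_1^{\otimes k}$ follows from $G_k\le G_1^{\otimes k}$.

Finally, tameness and the Cauchy--Schwarz inequality give an absolute constant $K'$ with
\begin{equation}\label{eq:tight}
\iint v(\omega,\omega')\,\mathbf 1\{\diam\omega\le K',\ \diam\omega'\le K'\}\dd P\dd P\ge g/2 .
\end{equation}
So in $\cM[R]$ the colliding pairs of pieces with endpoints in a fixed compact set have weight at least $cg_-$. This weight is a lower bound for the mass of $Z_1^{(\infty)}\otimes Z_1^{(\infty)}-Z_2^{(\infty)}$ on that set. Hence $S_2\ne S_1\otimes S_1$, and in particular $C_\alpha>0$.
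\end{proof}

\subsection{Bounding one renormalisation step}\label{sec22}

In this section $b$ is any sufficiently large power of two and $\eps$ is small depending on $b$. The model is balanced and $4K$-tame, with $g\le g_+$. It will be important that the constants $C,c$ do not depend on $b$.

Since $1-q=\rho\,(1/\rho-1+1/N)$, we have $\bar n=N(1+O_b(g))$. We decompose
\[
U=\sum_{0\le i<\log_2b}U_i,\qquad U_i=J\cdot\big(\eta(\cdot/2^{i+1})-\eta(\cdot/2^i)\big),
\]
and accordingly give each jump a random \emph{label} $i$. The label $i$ has probability of order $2^{-i\alpha}$. Given the label, the jump has density at most $C2^{-3i}$.

We consider either one chain, or two independent chains whose relative position is integrated over $\Lambda$. In the second case, a pair of pieces from different chains is a \emph{cross pair}.

\begin{lemma}[Collisions]\label{lem:coll}
\begin{enumerate}[(i)]
\item Fix the lengths of the chains. Let $\mathcal F$ be a forest on the pieces with at most three edges; if there are two chains, assume that it contains a cross pair. The event that all pairs in $\mathcal F$ collide has measure at most $Cg^{|\mathcal F|}$.
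\item For one chain, $\bE\sum_{i\ne i'}H(A_i,A_{i'})\,(1+\cp(\omega_i))\le CNg$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Condition on the shapes. Complete $\mathcal F$ to a spanning tree by adding pairs of consecutive pieces. The relative positions along the edges of a spanning tree are measure-preserving coordinates for the configuration modulo translation. At most three jumps are not edges of the tree, and we bound their densities by $C$. The other jumps integrate to one, and each edge of $\mathcal F$ integrates to $v$. To average the product of the $v$'s over the shapes, remove the leaves one at a time. By the Cauchy--Schwarz inequality, each leaf contributes at most $Cg$ times the value of $\cp$ at its neighbour, and all moments of $\cp$ are bounded.

(ii) Let $I$ be the largest label among $l$ jumps. For $i$ below the top label, $\bP(I\le i)\le\exp(-cl2^{-i\alpha})$. So the sum of $l$ jumps has density at most $C\,\bE2^{-3I}\le C(l^{-3/\alpha}+b^{-3})$. The expectation in (ii) is therefore at most
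\[
Cg\sum_{i,l\ge1}\bP(n\ge i+l)\,(l^{-3/\alpha}+b^{-3})\le CNg(1+Nb^{-3})\le CNg.\qedhere
\]
\end{proof}

\begin{lemma}[One step]\label{lem:step}
\begin{enumerate}[(i)]
\item $1/\rho'-1=N(1/\rho-1)+e$ with $0\le e\le C_1Ng$, and $g'=b^\eps g\,(1+O_b(g+\eps^2))$.
\item The next model is $K$-tame. Moreover, $\bE e^{c\tilde s}\le C$, where
\[
\tilde s=N^{-1}\textstyle\sum_i\cp(\omega_i)+b^{-1}\diam(\text{chain}).
\]
\item If the next model is balanced, then $g'\le g\,(1+2\eps\log b-g)$.
\end{enumerate}
\end{lemma}

The constant $C_1$ does not depend on $C_0$, and we set $C_0=2C_1$.

\begin{proof}
(i) We have $1/\rho'=(1+N(1/\rho-1))/\bP(\text{no collision})$, so the first claim follows from Lemma \ref{lem:coll}(ii). For two chains, the number $Q$ of cross collisions has integral $g\bar n^2$. By Lemma \ref{lem:coll}(i), the configurations with a cross collision and any further collision contribute $O_b(g^2)$. Hence $b^3g'=g\bar n^2(1+O_b(g))$. Now use $N^2b^{-3}=b^\eps(1+O(\eps^2))$.

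(ii) Until $K$ has been fixed, the constants in this part do not depend on $K$, provided that $b$ is large and $\eps$ is small in terms of $K$. Since $P'$ has density at most $2$ with respect to $\bP$, every function $f\ge0$ of shapes satisfies
\begin{equation}\label{eq:L2}
\Big\|\sum_if(\omega_i)\Big\|_{L^2(P')}\le C\big(N\|f\|_{L^1(P)}+\sqrt N\,\|f\|_{L^2(P)}\big).
\end{equation}
Bound $v'$ by $b^{-3}$ times the sum of $v$ over all cross pairs, and use $b^3g'\ge N^2g/2$. This gives
\[
\cp'(\text{chain})\le\frac CN\sum_i\Upsilon(\omega_i),\qquad
\Upsilon(\omega)=\frac{\|v(\omega,\cdot)\|_{L^1(P)}}g+\frac{\cp(\omega)}{\sqrt N}.
\]
The first term of $\Upsilon$ has mean exactly one, and $\Upsilon\le2s$. Therefore $\int e^{\lambda\Upsilon/N}\dd P\le1+2\lambda/N$ for $0<\lambda\le1$. Since $\bE(1+1/(8N))^n\le2$, we obtain $\bE e^{c\cp'}\le2$.

The starting points $x_i$ form a symmetric random walk. The jumps have length at most $2b$ and second moment at most $Cb^{2-\alpha}$. So each coordinate $\zeta$ of an increment satisfies $\bE e^{\lambda\zeta/b}\le1+C\lambda^2/N$ for $|\lambda|\le1$; the displacement $Y$ contributes only a $K$-dependent multiple of $\lambda^2b^{-2}$. Doob's inequality gives $\bE\exp(c\max_i|x_i|/b)\le C$. Also, for large $b$,
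\[
\bE\sum_ie^{\diam(\omega_i)/b}\,\mathbf 1\{\diam\omega_i>b\}\le1 .
\]
Thus $\int e^{cs}\dd P'\le C$ with constants independent of $K$. By H\"older's inequality, $P'$ is $K$-tame if $K$ is a large enough absolute constant. We fix such a $K$, large enough also for the beads and for Appendix \ref{app}. The bound on $\tilde s$ follows in the same way.

(iii) Write $b^3g'=\bE'Q-\bE'(Q-1)_+$, where $\bE'$ refers to two chains, each conditioned to have no internal collision. Cut a chain at a marked piece and drop the avoidance between the three parts. This shows that the expected number of pieces with shape in $\mathrm d\omega$ is at most
\[
\big(1+(1-1/N)\chi\big)^2\rho\,\chi^{-1}P(\mathrm d\omega).
\]
Both models are balanced and $\chi=N\rho'$, so this is at most $N(1+Cg)P(\mathrm d\omega)$. Hence $\bE'Q\le gN^2(1+Cg)$.

By Lemma \ref{lem:coll}(i), $\bE'(Q-1)_+$ is at least $\Sigma-O_b(g^3)$. Here $\Sigma$ is the unconditioned integral of the number of quadruples $i,i',l_1,l_2\ge1$ for which $A_i$ collides with $B_{i'}$ and $A_{i+l_1}$ collides with $B_{i'+l_2}$. Restrict these four shapes to have diameter at most $K'$. Given the four shapes and the first collision, the second relative position is a vector of norm at most $4K'$ plus an independent sum of $l=l_1+l_2$ jumps and $l-2$ displacements.

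We claim that this sum has density at least $cl^{-2}$ on the ball of radius $6K'$, whenever $C\le l\le cN$. Put $t=l^{1/\alpha}$ and choose two of the jumps. With probability at least $c$, all other jumps have length at most $t$ and, by Chebyshev's inequality, all other terms add up to a vector of norm at most $C't$. Restrict the two chosen jumps to be longer than $t$. Their sum then has density at least $ct^{-3-2\alpha}$ on the ball of radius $(C'+1)t$, since $t\le cb$. The $\binom l2$ choices give disjoint events, so the density is at least $ct^{-3}\ge cl^{-2}$, as claimed.

Together with \eqref{eq:tight}, the claim gives
\[
\Sigma\ge cN^2g^2\sum_{C\le l_1+l_2\le cN}(l_1+l_2)^{-2}\ge cN^2g^2\log N .
\]
Thus $g'\le b^\eps g\,\big(1+Cg-cg\log N+O_b(\eps^2)\big)$. This proves (iii) when $b$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
(i) If $g\ge g_+/2$, then $g'\le g$ by Lemma \ref{lem:step}(iii). Otherwise $g'\le2g\le g_+$. Lemma \ref{lem:step}(i) gives $g'\ge g(1+2\eps-C_bg)$, and we take $g_-=\eps/(2C_b)$. If $g\le2g_-$ then $g'\ge(1+\eps)g$. Otherwise $g'\ge g/2\ge g_-$.

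(ii) Put $u_j=1/\rho_j-1$. Consider an interval of activities on which the flow is balanced up to step $j$, with $u_j=\pm C_0g_j$ at its two ends. Such an interval exists for $j=0$. The next model depends continuously on the activity. By Lemma \ref{lem:step}(i), at the two ends $u_{j+1}$ has opposite signs and $|u_{j+1}|\ge C_1Ng_j>C_0g_{j+1}$. So a subinterval has the same property with $j+1$ in place of $j$. This gives the existence of $\rho^T$ and of a critical activity. The activity $\rho^T$ is unique because $\rho_T$ is strictly increasing in $\rho$.

Write $N_j\rho_j=\sum_na_n^{(j)}\rho^n$, where $a_n^{(j)}$ increases to a limit $a_n\le1$ as $j\to\infty$. We claim that a critical $\rho$ is the radius of convergence of $\sum a_n\rho^n$. The series diverges at $\rho$ because $N_j\rho_j\to\infty$. For the same reason, any fixed number of terms carries a vanishing fraction of $N_j\rho_j$. Hence for $\tilde\rho<\rho$ the corresponding values $\tilde\rho_j$ tend to $0$. Choose $j$ with $\tilde\rho_j<1$, and drop the avoidance across the jumps that have not been admitted by step $j$. This gives $\sum a_n\tilde\rho^n\le N_j\tilde\rho_j/(1-\tilde\rho_j)<\infty$, which proves the claim. So the critical activity is unique. Every limit point of $\rho^T$ is critical, by continuity.
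\end{proof}

\subsection{Linearising the flow}\label{sec23}

From now on the models are balanced and $4K$-tame with $g\in[g_-/2,g_+]$. Thus $g/\eps$ is bounded above and below by constants that depend only on $b$.

\paragraph{Insertions.}
A \emph{configuration} $\xi$ with $k\in\{1,2,3\}$ \emph{strands} consists of $k$ pairs of endpoints in $\Lambda$, a bounded set containing them, and an \emph{obstacle} $\psi$. The obstacle is a $[0,1]$-valued function of pieces. It is invariant under reversal, and equals $1$ on pieces that do not meet the bounded set. Put
\[
\cp(\psi)=g^{-1}\Big\|\int(1-\psi(x,\cdot))\dd x\Big\|_{L^2(P)} .
\]
The size $s(\xi)$ is $\cp(\psi)$ plus the diameter of the bounded set. Every configuration that occurs below is described by finitely many shapes, points and numbers in $[0,1]$.

An \emph{insertion} $O$ is a signed measure on configurations that is invariant under translations and under the simultaneous reversal of all strands. Masses and norms are taken per unit volume. We put
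\[
\|O\|_\lambda=\int e^{\lambda s(\xi)}\,|O|(\mathrm d\xi),\qquad \|O\|=\|O\|_\kappa,
\]
where $\kappa>0$ is a small absolute constant.

Let $F$ be a bounded, compactly supported function of $l$ pairs of endpoints. The \emph{response} $\langle O,F\rangle$ is the sum, over all injective assignments of the $k$ strands to the $l$ slots of $F$, of
\begin{equation}
\int O(\mathrm d\xi)\int F\ \prod_{i<i'}\big(1-H(B_i,B_{i'})\big)\prod_{i=1}^{l-k}\psi(B_i)\,W(\mathrm dB_i),
\end{equation}
where the pieces $B_i$ fill the remaining slots. Clearly $|\langle O,F\rangle|\le C(l,F)\|O\|$. We also allow sums of insertions with different numbers of strands. We write $O\equiv O'$ if all responses agree.

Two insertions play a special role. Let $O_\rho$ be the measure $W(\mathrm dA)$, with obstacle $1-H(A,\cdot)$. Let $O_g$ be the measure $-\frac12H(A,B)W(\mathrm dA)W(\mathrm dB)$, with obstacle $(1-H(A,\cdot))(1-H(B,\cdot))$. The response to $O_\rho$ is $\rho\,\partial_\rho Z_l(F)$. The response to $O_g$ is the derivative of $Z_l(F)$ at $t=1$ when $H$ is replaced by $tH$. By tameness, $\|O_\rho\|_{3\kappa}\le C$ and $\|O_g\|_{3\kappa}\le Cg$.

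\paragraph{Removing an obstacle.}
The \emph{ghost} $O^\circ$ is the image of $O$ under the map that keeps only the endpoints and sets $\psi=1$. Put $\psi_t=1-t(1-\psi)$. The identity
\[
\prod_i\psi(B_i)=1-\sum_i\big(1-\psi(B_i)\big)\int_0^1\prod_{i'\ne i}\psi_t(B_{i'})\dd t
\]
shows that, for $k\le2$,
\begin{equation}\label{eq:ghost}
O\equiv O^\circ+O^+ .
\end{equation}
Here $O^+$ has one more strand $B$. It is the measure $-O(\mathrm d\xi)\,(1-\psi(B))\,W(\mathrm dB)\dd t$, with obstacle $\psi_t\cdot(1-H(B,\cdot))$.

\paragraph{One step.}
By \eqref{eq:Zj}, a functional of the next model is a series of functionals $Z_l$ whose test functions contain factors $U$. Replace each of them by the response to $O$, and collect the chains that contain a strand of $O$. The result is the response to an insertion $\cL O$ for the next model, which is constructed as follows.

Divide the strands into $k'$ non-empty ordered groups. Join consecutive strands of a group either by a jump, or by a chain with a jump at each end. To each of the $2k'$ free ends, attach either nothing or a jump followed by a chain. Multiply by $\psi(A)$ for each added piece $A$, and by $1-H$ for each pair of added pieces. The new obstacle, evaluated on a chain $(B_i)$, is
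\begin{equation}\label{eq:newobs}
\prod_i\Big(\psi(B_i)\prod_{A\text{ added}}\big(1-H(A,B_i)\big)\Big).
\end{equation}
Finally scale by $1/b$ and multiply by $(Nb^3)^{-k'}$. Note that $\cL$ respects $\equiv$, and that it never increases the number of strands. We write $\cL_1O$ for the part with $k'=k$, in which no strands are joined.

The attachments to one free end have total weight $\bar n$ before the avoidance factors are included. They move that end by a random vector $Y^*$, which is a sum of $n-1$ jumps and $n-1$ displacements, with $n$ geometric of mean $\bar n$. For a ghost $R$, let $\cL_0R$ be the ghost obtained by moving each endpoint by an independent copy of $Y^*$, scaling, and multiplying by the same weights. Then
\begin{equation}\label{eq:massL0}
\mass\cL_0R=\bar n^{2k}\,b^3(Nb^3)^{-k}\,\mass R .
\end{equation}

\begin{lemma}[Bounds on insertions]\label{lem:ins}
\begin{enumerate}[(i)]
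\item $\|O^+\|_\lambda\le Cg\,\|O\|_{\lambda+\kappa}$ for $\lambda\in\{\kappa,2\kappa\}$. This remains true if $O^+$ is multiplied by the size of its configuration.
\item $\|\cL O\|_{4\kappa}\le C_b\|O\|$. If $O$ has three strands, then $\|\cL_1O\|\le\frac14\|O\|$.
\item $\|(\cL_1O)^\circ-\cL_0O^\circ\|\le C_b\,g\,\|O\|$.
\item If $R$ is a ghost of mass zero with one or two strands, then $\|\cL_0R\|\le\frac14\|R\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The new configuration has size at most $s(\xi)+s(B)$. By the Cauchy--Schwarz inequality and tameness, $\int(1-\psi(B))(1+s(B))e^{\lambda s(B)}W(\mathrm dB)\le Cg\cp(\psi)$. Powers of $s(\xi)$ are absorbed by $e^{\kappa s(\xi)}$.

(ii) By \eqref{eq:newobs} and \eqref{eq:L2}, the new obstacle has $\cp\le CN^{-1}(\cp(\psi)+\sum_A\cp(A))$. Hence the new configuration $\xi'$ satisfies
\begin{equation}\label{eq:size}
s(\xi')\le C\Big(1+\frac{s(\xi)}b+\sum_{\text{added chains}}\tilde s\Big).
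\end{equation}
Bound all avoidance factors by $1$, and use Lemma \ref{lem:step}(ii) with $\kappa$ small. Each free end then contributes at most $CN$. Each connection between two strands contributes at most $C_b$, since we may bound the density of its last jump by $C$. For large $b$, the first two terms in \eqref{eq:size} contribute at most $Ce^{\kappa s(\xi)}$. This proves the first claim. With three strands and no connections, the total factor is at most $CN^6b^3(Nb^3)^{-3}\le C/b$.

(iii) The two measures differ only through the avoidance factors. Their product differs from $1$ by at most the sum of $1-\psi(A)$ over added pieces plus the sum of $H(A,A')$ over added pairs. For each term, integrate first over a jump that separates $A$ from the strand, or from $A'$. This gives at most $C\int(1-\psi(x,\omega))\dd x$, or at most $Cv(\omega,\omega')$. Changing that jump alters the exponential weight by a bounded factor. The $L^2$ norms of the two bounds are at most $Cg\cp(\psi)$ and $Cg$. The claim follows from the Cauchy--Schwarz inequality and \eqref{eq:size}.

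(iv) Let $I$ be the largest label of a jump in $Y^*$, with $I=0$ if there is no jump. For $i$ below the top label, $\bP(I\le i)\le C2^{i\alpha}/N$. Let $\hat I$ be the maximum of two independent copies of $I$. Since $\alpha>4/3$,
\begin{equation}\label{eq:label}
\|2^{-I}\|_{4/3}\le Cb^{-1},\qquad\|4^{-\hat I}\|_{4/3}\le Cb^{-2}.
\end{equation}
The law of a jump with label $i$ is within $C\eps^2$, in total variation, of a density that is smooth on the scale $2^i$. So its first difference with shift $y\in\Lambda$ has variation at most $C((1+|y|)2^{-i}+\eps^2)$. Its symmetric second difference has variation at most $C((1+|y|)^24^{-i}+\eps^2)$. We apply these bounds to a jump with the largest label, after conditioning on everything else. The exponential weight is handled by H\"older's inequality with exponents $4/3$ and $4$, using \eqref{eq:label} and Lemma \ref{lem:step}(ii).

If $R$ has one strand, it is a measure on the difference $y$ of the two endpoints, and it is even by reversal invariance. Having mass zero, its convolution with the law of $Y^*_1+Y^*_2$ is an integral of symmetric second differences. Hence $\|\cL_0R\|\le CN(b^{-2}+\eps^2)\|R\|$.

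If $R$ has two strands, put the first endpoint at the origin. Since the mass is zero, we may subtract from each configuration the one with all four endpoints at the origin. Moving the endpoints one at a time gives $\|\cL_0R\|\le CN^2b^{-3}(b^{-1}+\eps^2)\|R\|$.

Both factors are at most $1/4$ when $b$ is large and $\eps$ is small.
\end{proof}

We now fix $b$.

\paragraph{Normal form.}
Let $O=O_1+O_2+O_3$, where $O_k$ has $k$ strands. Define successively
\begin{align*}
m&=\mass O_1/\mass O_\rho,&R_1&=(O_1-mO_\rho)^\circ,&\tilde O_2&=O_2+(O_1-mO_\rho)^+,\\
\theta&=\mass\tilde O_2/\mass O_g,&R_2&=(\tilde O_2-\theta O_g)^\circ,&R_3&=O_3+(\tilde O_2-\theta O_g)^+ .
\end{align*}
These depend linearly on $O$, and \eqref{eq:ghost} gives
\begin{equation}\label{eq:nf}
O\equiv mO_\rho+\theta O_g+R_1+R_2+R_3 .
\end{equation}
The ghosts $R_1,R_2$ have mass zero. By Lemma \ref{lem:ins}(i),
\begin{equation}\label{eq:nfb}
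|m|+\|R_1\|\le C\|O_1\|_{3\kappa},\qquad
g|\theta|+\|R_2\|+g^{-1}\|R_3-O_3\|\le Cg\|O_1\|_{3\kappa}+C\|O_2\|_{2\kappa}.
\end{equation}
The masses of $Z_1$ and of $Z_1\otimes Z_1-Z_2$ are $\rho$ and $\rho^2g$. Their responses to \eqref{eq:nf} are $m\rho$ and $(2m+\theta)\rho^2g$. So $m$ and $\theta$ depend only on the class of $O$ under $\equiv$: they are the responses of $\log\rho$ and $\log g$.

The \emph{linearised flow} applies $\cL$ to \eqref{eq:nf} and puts the result in normal form again. We use the coordinates
\[
\mu=\frac m\eps,\quad r_1=\frac{\|R_1\|}\eps,\quad r_2=\frac{\|R_2\|}\eps,\quad r_3=\frac{\|R_3\|}{\eps^2},\quad
r=r_1+r_2+r_3,\quad X=|\theta|+|\mu|+r .
\]

\begin{lemma}[Triangular structure]\label{lem:tri}
One step of the linearised flow satisfies
\begin{align}
|\theta'-\theta|&\le C_b\eps X,\label{eq:t1}\\
r_2'&\le\tfrac12r_2+C_b|\theta|+C_b\eps X,\label{eq:t2}\\
|\mu|&\le\tfrac12|\mu'|+C_b(|\theta|+r_2)+C_b\eps X,\label{eq:t3}\\
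r_1'+r_3'&\le\tfrac12(r_1+r_3)+C_b(|\theta|+r_2+|\mu|)+C_b\eps X.\label{eq:t4}
\end{align}
\end{lemma}

\begin{proof}
Let $O_k'$ be the $k$-strand part of the image of \eqref{eq:nf} under $\cL$. By Lemma \ref{lem:ins}(ii), with errors measured in $\|\cdot\|_{4\kappa}$,
\begin{align*}
O_1'&=m\,\cL_1O_\rho+\cL_1R_1+O_b\big(\eps|\theta|+\eps r_2+\eps^2r_3\big),\\
O_2'&=\theta\,\cL_1O_g+\cL_1R_2+O_b(\eps^2r_3),\\
O_3'&=\cL_1R_3 .
\end{align*}
In particular $\|O_1'\|_{4\kappa}\le C_b\eps X$. By \eqref{eq:nfb}, $O'_1$ contributes only $O_b(\eps X)$ to $\theta'$, $r_2'$ and $r_3'$.

By Lemma \ref{lem:ins}(iii), \eqref{eq:massL0} and Lemma \ref{lem:step}(i), the masses of $\cL_1O_g$ and $\cL_1O_\rho$ are $1+O_b(\eps)$ and $N(1+O_b(\eps))$ times the masses of the new $O_g$ and $O_\rho$. For $k=1,2$, the ghost of $\cL_1R_k$ is $\cL_0R_k+O_b(\eps^2r_k)$, and $\cL_0R_k$ has mass zero. Taking masses gives \eqref{eq:t1} and \eqref{eq:t3}. Taking ghosts and using Lemma \ref{lem:ins}(iv) gives \eqref{eq:t2} and the bound on $r'_1$ in \eqref{eq:t4}. The bound on $r_3'$ follows from Lemma \ref{lem:ins}(ii) and \eqref{eq:nfb}.
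\end{proof}

\subsection{Contraction}\label{sec24}

The bound \eqref{eq:t1} does not decide whether $\theta$ grows or decays. The next lemma settles this without computing any coefficient. It uses only that the first correction to $g$ is quadratic in the interaction.

\begin{lemma}[The marginal direction]\label{lem:marg}
Fix $p\ge1$ and let $\eps$ be small depending on $p$. Suppose that the flow is balanced up to step $j+p$. There is an $m$ such that the linearised flow started from $O_g+mO_\rho$ at step $j$ has $\mu_{j+p}=0$ and
\[
\theta_{j+p}=\frac{g_{j+p}}{g_j}\big(1-p\,\eps\log b+O_b(\eps)\big).
\]
The constant in $O_b(\eps)$ does not depend on $p$.
\end{lemma}

\begin{proof}
We make a single step with the factor $\beta=b^p$, and use the notation of Section \ref{sec22} for this step. Replace $H$ by $tH$ for the pieces of $\cM_j$. The weight of a chain then contains the factor $\prod(1-tH)$ over its internal pairs. Let $\chi(\rho,t)$ be the total weight of one chain. Let $I(\rho,t)$ be the total weight of two chains, with the additional factor $1-\prod_{\rm cross}(1-tH)$. Then $\mu_{j+p}$ is proportional to $\partial\log\chi$, and $\theta_{j+p}=\partial\log(I/\chi^2)$, where $\partial=\partial_t+m\rho\,\partial_\rho$ at $t=1$.

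We expand the products. A graph that contains a cross pair but no forest with three edges is a single edge, a pair of edges, or a triangle with two cross pairs. If the collisions form any other graph containing a cross pair, then the integrand, its truncated expansion and their derivatives are bounded by a polynomial in the chain lengths. By Lemma \ref{lem:coll}(i), such configurations contribute $O_\beta(g^3)$. Treating one chain in the same way, we obtain
\[
\chi=\rho\bar n\,(1-t\sigma+E_1),\qquad
\frac I{\chi^2}=g\bar n^2\,t\,(1+t\Gamma+t^2\Delta+E_2).
\]
Here $\sigma,\Gamma,\Delta$ depend only on $\rho$, and they and their derivatives are $O_\beta(g)$. The errors $E_1,E_2$ and their first derivatives are $O_\beta(g^2)$ at $t=1$. The term $\Delta$ comes from the triangles. Dropping one cross pair of the triangle and using Lemma \ref{lem:coll}(ii) gives $|\Delta|\le Cg$, uniformly in $\beta$.

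Put $y=(1-1/N)\chi=(\bar n-1)(1-t\sigma+E_1)$. Since $\rho\,\partial_\rho\log(\bar n-1)=\bar n$, the equation $\partial\log y=0$ has a solution $m=O_\beta(g)$. For this $m$,
\[
\partial\log\bar n=\frac{\bar n-1}{\bar n}\,\sigma+O_\beta(g^2)=\log\frac{\bar n}{1+y}+O_\beta(g^2).
\]
Therefore
\[
\theta_{j+p}=1+\Gamma+2\Delta+2\log\frac{\bar n}{1+y}+O_\beta(g^2)
=1+\log\frac{\beta^3g_{j+p}}{g_j(1+y)^2}+\Delta+O_\beta(g^2),
\]
where we used $I/\chi^2=\beta^3g_{j+p}$ at $t=1$. Because $\cM_{j+p}$ is balanced, $1+y=1+(N-1)\rho_{j+p}=N(1+O(g_+))$, uniformly in $\beta$. Finally, $N^2\beta^{-3}=\beta^\eps(1+O(\eps^2))$ and $g_{j+p}/g_j=1+O_\beta(\eps)$. The claim follows when $\eps$ is small depending on $\beta$.
\end{proof}

In the rest of this section, a subscript $j$ on $X$, $r$, $\mu$ or $\theta$ denotes the step.

\begin{prop}[Linear stability]\label{prop:lin}
Let $\cM_0$ be $4K$-tame with $g_0\in[g_-/2,g_+]$, and let its flow be balanced up to step $T$. Every solution of the linearised flow satisfies
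\[
X_j\le C_b\Big(e^{-\eps j/2}\,(|\theta_0|+r_0)+e^{-\eps(T-j)/2}\,|\mu_T|\Big),\qquad0\le j\le T .
\]
\end{prop}

\begin{proof}
Let $w_i$, $j_0\le i\le j_1$, be positive weights with $w_{i\pm1}\le\frac54w_i$. Divide \eqref{eq:t2}, \eqref{eq:t3} and \eqref{eq:t4} by the weights, take maxima, and use the three inequalities in this order. The terms $C_b\eps X$ can be absorbed, and we obtain
\begin{equation}\label{eq:slave}
\max_i\frac{X_i}{w_i}\le C_b\Big(\max_i\frac{|\theta_i|}{w_i}+\frac{r_{j_0}}{w_{j_0}}+\frac{|\mu_{j_1}|}{w_{j_1}}\Big).
\end{equation}

Consider a block $[j,j+p]\subset[0,T]$. Subtract from our solution $\theta_j$ times the solution in Lemma \ref{lem:marg}, and mark the difference by a hat. Then $\hat\theta_j=0$, $\hat r_j=r_j$ and $\hat\mu_{j+p}=\mu_{j+p}$. Take the weights
\[
\hat w_i=(4/5)^{i-j}+(4/5)^{j+p-i}+1/p,
\]
whose sum is at most $12$, and put $M=\max_i\hat X_i/\hat w_i$. By \eqref{eq:t1}, $|\hat\theta_i|\le C_b\eps M$ throughout the block. So \eqref{eq:slave} gives $M\le C_b(p\eps M+X_j+X_{j+p})$. When $p\eps$ is small, it follows that $|\hat\theta_{j+p}|\le C_b\eps(X_j+X_{j+p})$. Combining this with Lemma \ref{lem:marg},
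\begin{equation}\label{eq:block}
\frac{|\theta_{j+p}|}{g_{j+p}}\le e^{-p\eps}\,\frac{|\theta_j|}{g_j}+C_b(X_j+X_{j+p}).
\end{equation}

Now let $w_j$ be the bracket in the statement. If it vanishes, use an arbitrarily small positive constant instead. Put $\Theta=\max_j|\theta_j|/w_j$. By \eqref{eq:slave}, $X_j\le C_b(\Theta+1)w_j$. Iterate \eqref{eq:block}, using $w_{j-i}\le e^{\eps i/2}w_j$ and $\sum_ie^{-ip\eps/2}\le C/(p\eps)$. For $j$ a multiple of $p$ this gives
\[
|\theta_j|\le C_b\big(1+(\Theta+1)/p\big)\,w_j .
\]
Between multiples of $p$, \eqref{eq:t1} adds at most $C_b\,p\eps\,(\Theta+1)w_j$. Thus $\Theta\le C_b+C_b(1/p+p\eps)(\Theta+1)$. Choosing first $p$ large and then $\eps$ small, we conclude that $\Theta\le C_b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
By passing through at most $C_b$ intermediate critical bead models, we may assume that $g^0/g^1\in[\frac12,2]$. Give the two shape laws different colours and put $P^\lambda=(1-\lambda)P^0+\lambda P^1$. Then $g^\lambda=(1-\lambda)^2g^0+\lambda^2g^1$ lies in $[g_-/2,g_+]$. The function $\cp$ increases by at most a factor $4$, so $P^\lambda$ is $4K$-tame.

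Fix $T\ge j$, and let $\rho(\lambda)$ be the activity $\rho^T$ for $P^\lambda$. The quantities $\rho_T$ and $Z_{k,j}(F)$ are power series in $(1-\lambda)\rho$ and $\lambda\rho$. They converge near these values because $q<1$ at every step. Since $\partial_\rho\rho_T>0$, the function $\rho(\lambda)$ is smooth.

By termwise differentiation, $\frac{\mathrm d}{\mathrm d\lambda}Z_{k,j}(F)$ is the response at step $j$ to the linearised flow started from
\[
\rho\dd x\,(P^1-P^0)(\mathrm d\omega)+\frac{\dot\rho}\rho\,O_\rho,
\]
with obstacle $1-H(A,\cdot)$. The second term does not affect $\theta_0$ or $r_0$. So $|\theta_0|+r_0\le C(\eps)$ by \eqref{eq:nfb}. Also $\mu_T=0$, because $\rho_T=1$ for all $\lambda$. Proposition \ref{prop:lin} therefore bounds the derivative by $C(\eps,k,F)e^{-\eps j/2}$. Integrate over $\lambda$ and let $T\to\infty$, using Proposition \ref{prop:flow}(ii).
\end{proof}

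\section{Conformal covariance: Proof of Theorem \ref{thm2}}\label{sec3}

\begin{proof}[Proof of Theorem \ref{thm2}]
We work with the reference model $\cM^*$, for which $N=b^\alpha$. Constants may now depend on $\eps$, $k$ and the test function. Fix $e\in\R^3$ and put
\[
V(x)=2(e\cdot x)x-|x|^2e,\qquad\sigma(x)=2\,e\cdot x .
\]
The flow $\varphi_t$ of $V$ consists of M\"obius maps, with $|\varphi_t'|=1+t\sigma+o(t)$. For a smooth, compactly supported function $F$ of $2k$ points $x_a$, let
\[
\cD F=\sum_{a=1}^{2k}\Big(V(x_a)\cdot\nabla_a+\frac{3+\alpha}2\,\sigma(x_a)\Big)F .
\]
The main task is to prove that
\begin{equation}\label{eq:ward}
S_k(\cD F)=0 .
\end{equation}

\paragraph{A change of variables.}
A piece of $\cM^*$ is a point together with a ball, and $W$ has a smooth density in the point, the centre and the radius. M\"obius maps send balls to balls and preserve disjointness. They also satisfy
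\[
|\varphi x-\varphi y|^2=|\varphi'(x)|\,|\varphi'(y)|\,|x-y|^2 .
\]
Fix the number of beads in $Z_k^{(j)}(F)$. The integrand then has compact support, so for small $t$ we may substitute $\varphi_t(A)$ for each bead $A$. The power law in the jump kernel produces a factor $|\varphi_t'|^{-(3+\alpha)/2}$ at both ends of each jump. The substitution therefore has three effects:
\begin{itemize}
\item $F$ becomes $F_t=(F\circ\varphi_t)\prod_a|\varphi_t'(x_a)|^{(3+\alpha)/2}$;
\item $W$ becomes $|\varphi_t'|^{-3-\alpha}$ times its pull-back;
\item the lower cut-off $\eta$ and the upper cut-off $\eta(\cdot/b^j)$ are evaluated at $\varphi_tx-\varphi_ty$ in place of $x-y$.
\end{itemize}
Differentiate at $t=0$ and sum over the number of beads. The sums converge absolutely, as one sees by cutting the chain at the bead or jump being varied. We obtain
\begin{equation}\label{eq:cv}
Z_k^{(j)}(\cD F)+\mathcal I^{(j)}(F)+\mathcal E^{(j)}(F)=0 .
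\end{equation}
Here $\mathcal I^{(j)}$ comes from the beads and the lower cut-off, and $\mathcal E^{(j)}$ comes from the upper cut-off.

We apply \eqref{eq:cv} to $F(\cdot/R)$ with $R=b^i$ and $j=i+l$, and divide by $R^{1+k(3+\alpha)}$. We then let $i\to\infty$ and afterwards $l\to\infty$. Since $\cD(F(\cdot/R))=R\,(\cD F)(\cdot/R)$, the first term tends to $S_k(\cD F)$ by \eqref{eq:Zj} and \eqref{eq:Sk}. It remains to show that the other two terms vanish in the limit.

\paragraph{The upper cut-off.}
The varied jump from $u$ to $u'$ has weight at most $Cb^{-j(3+\alpha)}|u+u'|$ and length at most $2b^j$. It separates two chains, each of total weight at most $2b^{j\alpha}$ and mean diameter at most $Cb^j$. Their other endpoints lie in a ball of radius $CR$. By \eqref{eq:IR}, each of the remaining $k-1$ chains contributes at most $CR^{3+\alpha}$. Hence
\begin{equation}
R^{-1-k(3+\alpha)}\big|\mathcal E^{(j)}(F(\cdot/R))\big|\le CR^{-4-\alpha}\,R^6\,b^{j(\alpha-2)}=Cb^{l(\alpha-2)} .
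\end{equation}
This tends to zero because $\alpha<2$.

\paragraph{Dilations.}
Consider first the same variation of the beads and the lower cut-off with $V(x)=x$ and $\sigma=1$. After one step it is a one-strand insertion $\Theta_1$, consisting of chains with one varied bead or jump. Its norm $\|\Theta_1\|_{4\kappa}$ is finite by Lemma \ref{lem:step}(ii). Let $\Theta_j$ be the linearised flow started from $\Theta_1$, in normal form.

Undoing the dilation shows that the response of $\log\rho_j$ equals $-\alpha$ plus the logarithmic derivative of $N_j\rho_j$ with respect to the upper cut-off. Cutting at the varied jump bounds this derivative by a constant. So $\mu_j$ is bounded. Letting $T\to\infty$ in Proposition \ref{prop:lin} gives
\begin{equation}\label{eq:dil}
X(\Theta_j)\le Ce^{-\eps j/2}.
\end{equation}

\paragraph{Special conformal maps.}
We return to the quadratic field $V$. Around any point $x_0$,
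\[
V(x_0+x)=V(x_0)+\sigma(x_0)\,x+\Omega x+V(x),
\]
with an antisymmetric matrix $\Omega$. Translations and rotations preserve $W$. So the variation of $W$ at a bead with point $x_0$ is $\sigma(x_0)$ times its variation under dilations, plus a translation invariant term. The latter is \emph{odd}, meaning that it changes sign under the reflection $x\mapsto-x$. The variation of the lower cut-off is $\sigma$ at the midpoint of the jump, times its variation under dilations.

For an insertion $O$, let $O^\sigma$ denote $O$ multiplied by the value of $\sigma$ at the barycentre of its endpoints. Responses, the map $\cL$ and the identity \eqref{eq:ghost} all make sense for such measures, although they are not translation invariant.

Since $\sigma$ is linear, the difference between its values at two points of a configuration is translation invariant. It is also odd, and bounded by a constant times the diameter. Hence, after one step, the variation defining $\mathcal I$ is equivalent to $b(\Theta_1^\sigma+\Xi_1)$, where $\Xi_1$ is an odd insertion with $X(\Xi_1)<\infty$. The factor $b$ comes from the change of units.

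The same happens at every later step. The maps $\cL$ and $O\mapsto O^+$ move the barycentre, while taking the ghost does not. The resulting extra factor of the diameter is covered by parts (i) and (ii) of Lemma \ref{lem:ins}. Following the construction of the normal form, we therefore get
\[
\cL(\Theta_j^\sigma)\equiv b\,\big(\Theta_{j+1}^\sigma+\Xi_{j+1}\big),\qquad X(\Xi_{j+1})\le CX(\Theta_j).
\]
Here $\Xi_{j+1}$ is translation and reversal invariant. It is odd because $\Theta_j$ is invariant under $x\mapsto-x$.

The linearised flow commutes with the reflection, and $\mu$ is invariant under it. So an odd insertion has $\mu=0$ at all later steps, and Proposition \ref{prop:lin} shows that it decays. Write $\Xi_{j',j}$ for $\Xi_{j'}$ evolved to step $j$. By \eqref{eq:dil}, $X(\Xi_{j',j})\le Ce^{-\eps j/2}$. At step $j$ the whole variation is equivalent to
\[
b^j\Big(\Theta_j^\sigma+\sum_{j'=1}^jb^{j'-j}\,\Xi_{j',j}\Big).
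\]
The function $\sigma$ is bounded on the convex hull of the support of any test function. Hence, for fixed $l$,
\[
R^{-1-k(3+\alpha)}\big|\mathcal I^{(j)}(F(\cdot/R))\big|\le C(l)\,e^{-\eps j/2}\longrightarrow0\qquad(i\to\infty).
\]
This proves \eqref{eq:ward}.

\paragraph{Integration.}
Only points on the line $\R e$ reach infinity under the flow of $V$. Suppose that $F$ is supported on configurations that avoid this line. Then $F_t$ is smooth with compact support for all $t$, and $\partial_tF_t=\cD F_t$. By \eqref{eq:ward}, $S_k(F_t)$ is constant in $t$. Since $S_k$ is absolutely continuous, this is the asserted covariance for $\varphi=\varphi_t$. Covariance under all similarities was shown in Section \ref{sec21}. The similarities and the maps $\varphi_t$, for all $e$, generate the M\"obius group.
\end{proof}

\section{The trace: Proof of Theorem \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm3}]
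We may assume $f\ge0$. Let $M_R$ be the finite measure that gives the rescaled walk $\omega/R$ the weight $AR^{-3-\alpha}w(\omega)f(\omega_0/R,\omega_{\rm end}/R)$. By \eqref{eq:IR}, for each compact set $E$ and all large $R$,
\begin{equation}\label{eq:Gb}
\sup_x\ R^{-\alpha}\sum_{y\in RE}G_1(x,y)\le C(E).
\end{equation}

We first treat the point process $\mathcal J$ of rescaled steps $(u,u')$, on the space $\{u\ne u'\}$. Deleting $l$ steps from a self-avoiding walk leaves $l+1$ disjoint self-avoiding walks. Also, $R^{3+\alpha}z_cD(Rx)/A$ converges to $\gamma|x|^{-3-\alpha}$ uniformly on compact sets away from $0$. By Theorem \ref{thm1}, the $M_R$-intensity of chronologically ordered $l$-tuples of steps, jointly with the endpoints, converges vaguely to the measure with density
\begin{equation}\label{eq:mom}
f(x,y)\,s_{l+1}(x,u_1,u_1',u_2,\dots,u_l',y)\prod_{i=1}^l\gamma|u_i-u_i'|^{-3-\alpha}.
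\end{equation}
By \eqref{eq:Gb}, when the steps are restricted to a compact set, these intensities have mass at most $C^{l+1}$. The factorial moments thus grow at most like $C^ll!$, and they determine the law. So the joint law of the endpoints and $\mathcal J$ converges. By Theorem \ref{thm2}, a M\"obius map changes \eqref{eq:mom} at each interior point by the factor $|\varphi'|^{-(3-\alpha)/2-(3+\alpha)/2}$, which cancels the Jacobian. Hence the limit law of $(x,y,\mathcal J)$ transforms exactly as $S_1$ does.

We next recover the trace from $\mathcal J$. By \eqref{eq:IR} and the tameness of $\cM[b^jR]$, the walks that leave a ball of large radius $t$ have $M_R$-mass at most
\[
Cb^{j(\alpha-3)}+Cb^{j\alpha}\exp(-ct/b^j)
\]
for every $j$. This can be made arbitrarily small, uniformly in $R$.

Fix $t$ and a small $\delta>0$. Mark each step $x$ of the unscaled walk independently with probability $1-\eta(x/(\delta R))$. Marked steps have length at least $\delta R$, and they cut the walk into pieces of $\cM[\delta R]$. Single out one piece and drop its avoidance with the rest. By \eqref{eq:Gb}, the part before it and the part after it each have weight at most $C\delta^{-\alpha}$. By tameness, the walks that stay in the ball and have a piece of rescaled diameter greater than $\sqrt\delta$ therefore have mass at most $C\delta^{-C}e^{-c/\sqrt\delta}$.

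Outside these events, the trace is within distance $\sqrt\delta$ of the finite set formed by $x$, $y$ and the endpoints of the steps of length at least $\delta$. This finite set converges in law, since the intensities \eqref{eq:mom} are absolutely continuous and the walks are tight. Let $\delta\to0$ and use the approximation theorem for weak convergence \cite[Theorem 4.2]{B}. We find that the trace converges, jointly with $(x,y)$, to the closure of the set consisting of $x$, $y$ and all endpoints of steps in $\mathcal J$. This set is almost surely compact. Its construction commutes with M\"obius maps, regarded as homeomorphisms of the sphere.

Disintegrate the limit as $S_1(\mathrm dx,\mathrm dy)\,\tilde{\mathbb P}_{x,y}$. For each M\"obius map $\varphi$ we have $\varphi_*\tilde{\mathbb P}_{x,y}=\tilde{\mathbb P}_{\varphi x,\varphi y}$ for almost all $(x,y)$. The M\"obius group acts transitively on pairs of distinct points. So, by Fubini's theorem, for every pair $(x,y)$ the measure $\varphi^{-1}_*\tilde{\mathbb P}_{\varphi x,\varphi y}$ is the same for Haar-almost every $\varphi$. Call it $\mathbb P_{x,y}$. It agrees with $\tilde{\mathbb P}_{x,y}$ almost everywhere, and it has the asserted invariance for all $\varphi,x,y$. By invariance under similarities, it is carried by compact subsets of $\R^3$ for all $x\ne y$ in $\R^3$.
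\end{proof}

\appendix
\section{The step distribution and the first scale}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:entry}]
Let $M$ be large, depending on $h$ and $\eps$, and let $r\in[ML,bML]$. Then $r^3D(rx)/\tau(r)$ is a kernel in the sense of Section \ref{sec21} once $L$ is large. Write $\tau=\tau(r)$. Since $\sum_yh(y/L)\asymp L^3$, we have $\|D\|_\infty=O(L^{-3})$ and $\tau\asymp(L/r)^\alpha$, with constants depending on $h$. We take $M$ so large that $\tau\le1/10$ and
\begin{equation}\label{eq:var}
\sum_{|x|\le2r}|x|^2D(x)\le C\tau r^2
\end{equation}
with an absolute constant. This is possible because the region in which $h(\cdot/L)$ is not yet close to a power contributes only $O(L^2)$, whereas $\tau r^2\ge c(h)L^2M^{2-\alpha}$.

Define $\cM[r]$ with a variable fugacity $z$ in place of $z_c$. Without self-avoidance its activity would be $\rho_{\rm free}=z\tau/(1-z(1-\tau))$. Restrict $z$ to the interval on which $\rho_{\rm free}\in[\frac12,2]$. The number $n$ of vertices of the free walk is then geometric. Its mean lies between $c/\tau$ and $C/\tau$, and is bounded uniformly in $L$.

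A self-intersection forces one step to take a prescribed value. So does an equality $\omega_i-\omega'_{i'}=\omega_l-\omega'_{l'}$ between two independent walks, when $(i,i')\ne(l,l')$. These events therefore have probability $O(L^{-3})$. It follows that as $L\to\infty$, uniformly in $z$ and $r$,
\[
\rho=\rho_{\rm free}(1+o(1)),\qquad g=r^{-3}(\mathbb En)^2(1+o(1)).
\]
Since $v\le r^{-3}nn'$, we obtain $\cp(\omega)\le C\tau n$. By \eqref{eq:var} and Doob's inequality, as in Lemma \ref{lem:step}(ii), the rescaled diameter has an exponential moment with absolute constants. Hence the model is $K$-tame. For large $L$, we also have $g\le g_+$, and $g$ is bounded below by a positive constant depending on $L$.

As $z$ runs through its interval, $1/\rho-1$ moves continuously from about $1$ to about $-\frac12$. The nested interval argument in the proof of Proposition \ref{prop:flow}(ii) gives a value of $z$ for which the model is critical. The uniqueness argument there, applied to the series in $z$, shows that this value is the radius of convergence of $\sum c_nz^n$. So it equals $z_c$.

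By Proposition \ref{prop:flow}(i), the models $\cM[b^jr]$ are $K$-tame, and $g_j\in[g_-,g_+]$ for all $j$ beyond a bound that is uniform in $r\in[ML,bML]$. Every sufficiently large scale is of this form.
\end{proof}

\end{document}
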